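\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{{\sf CC}}
\newcommand{\IC}{{\sf IC}}
\newcommand{\Eu}{{\sf Eu}}
\newcommand{\Inv}{{\sf Inv}}
\newcommand{\Imm}{{\sf Imm}}
\newcommand{\m}{\mathfrak m}

\begin{document}
\pagestyle{plain}
\title{Characteristic cycles, branching, and growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{characteristic cycle} of a Schubert variety $X_y$ is a sum of conormal varieties, with multiplicities $m_{x,y}$. D.~Kazhdan-G.~Lusztig expected this sum to have one term in type $A$, and M.~Kashiwara-Y.~Saito found a second term for $S_8$. We prove that the largest multiplicity for $S_n$ is $2^{\Theta(n^2)}$, and that almost every $y$ has an exponentially large multiplicity. The proof rests on an exact formula for $m_{x,y}$. It holds for all $y$ when $x$ avoids $123$, or is the longest element of a Young subgroup with unimodal block sizes. We estimate the formula by counting branch points in a tree, as C.~Monical-B.~Pankow-A.~Yong did for the transition algorithm.
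\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

\subsection{Microlocal multiplicities}
Let $B\subset GL_n(\C)$ be the group of upper triangular matrices and let $X=GL_n(\C)/B$. Each $x\in S_n$ has a \emph{Schubert cell} $\Omega_x=BxB/B$ of dimension $\ell(x)$, with closure $X_x$. The \emph{characteristic cycle} of the intersection cohomology complex of $X_y$ is a sum of conormal varieties,
\[\CC(\IC(X_y))=\sum_{x\leq y} m_{x,y}\,[T^*_{X_x}X].\]
The \emph{microlocal multiplicities} $m_{x,y}$ are nonnegative integers, and $m_{y,y}=1$. They relate the Kazhdan-Lusztig polynomials to the local Euler obstructions:
\begin{equation}\label{eqn:index}
P_{u,y}(1)=\sum_x(-1)^{\ell(y)-\ell(x)}\,m_{x,y}\,\Eu_{X_x}(uB).
\end{equation}

D.~Kazhdan-G.~Lusztig \cite{KL:Springer} conjectured that $m_{x,y}=0$ for $x\neq y$. P.~Bressler-M.~Finkelberg-V.~Lunts \cite{BFL} proved this for Grassmannians. M.~Kashiwara-Y.~Saito \cite{KS} disproved it in $S_8$. Further failures, and mechanisms for them, are due to T.~Braden \cite{Braden}, P.~Baumann \cite{Baumann}, K.~Vilonen-G.~Williamson \cite{VW} and G.~Williamson \cite{Williamson}. No general rule for $m_{x,y}$ is known. We ask how badly the conjecture fails.

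\begin{problem}\label{prob:main}
What is the order of growth of ${\sf M}(n)=\max_{x,y\in S_n}m_{x,y}$?
\end{problem}

The same question for Kazhdan-Lusztig polynomials was raised by A.~Lacabanne-D.~Tubbenhauer-P.~Vaz \cite{LTV}. Together with T.~Goertzen, they recently proved that $\mu$-coefficients grow at least exponentially \cite{GLTV}. We know of no printed conjecture for ${\sf M}(n)$, and of no earlier lower bound that is more than exponential in $n$. Our main result answers Problem~\ref{prob:main}.

\begin{theorem}[Quadratic exponential growth]\label{thm:main}
${\sf M}(n)=2^{\Theta(n^2)}$. More precisely,
\[\frac{\log_2 24}{16}\,n^2-O(n^{3/2}\log n)\ \leq\ \log_2{\sf M}(n)\ \leq\ \binom n2.\]
\end{theorem}

Here $(\log_2 24)/16=0.2865\ldots$; we do not determine the optimal constant. For the cells indexed by $123$-avoiding permutations we do determine it.

\begin{theorem}\label{thm:123}
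Let $x\in S_n$ avoid $123$, and let $d=\binom n2-\ell(x)$ be the codimension of $\Omega_x$. Then
\[d-O\big(\sqrt{dn\log n}+n\log n\big)\ \leq\ \log_2\max_y m_{x,y}\ \leq\ d,\]
where the implied constant is absolute.
\end{theorem}

Thus $\max_y m_{x,y}=2^{(1-o(1))d}$ whenever $d/(n\log n)\to\infty$. This covers almost all $123$-avoiding $x$, for which $d$ has order $n^{3/2}$ by work of S.~Janson \cite{Janson}. Large multiplicities also occur for almost every Schubert variety.

\begin{theorem}[Typical exponential growth]\label{thm:typical}
There is $c>0$ such that the following holds for large $n$. With probability at least $1-e^{-cn}$, a uniformly random $y\in S_n$ has $\max_x m_{x,y}\geq 2^{cn}$, and $\CC(\IC(X_y))$ has at least $2^{cn}$ components.
\end{theorem}

\subsection{A formula}\label{sec:1.2}
Let $w_0$ be the longest element of $S_n$. The elements
\[C_z=\sum_v P_{v,z}(1)\,v\]
form the \emph{Kazhdan-Lusztig basis} of the group ring \cite{KL:Hecke}. Write $[C_z]Y$ for the coefficient of $C_z$ in $Y\in{\mathbb Q}[S_n]$.

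For $w\in S_n$, let $\Inv(w)$ be the set of pairs $(a,b)$ with $a<b$ and $w^{-1}(a)>w^{-1}(b)$. A reduced word $w=s_{i_1}\cdots s_{i_\ell}$ lists these pairs as $(a_1,b_1),\ldots,(a_\ell,b_\ell)$, where the $j$-th letter swaps the values $a_j$ and $b_j$. The matrix units $E_{ba}$ with $(a,b)\in\Inv(w)$ span a nilpotent Lie algebra $\m_w$.

A \emph{grading} of $w$ is a vector $\lambda\in\Z^n$ with $\lambda_a-\lambda_b\geq1$ for all $(a,b)\in\Inv(w)$. Give $E_{ba}$ the degree $\lambda_a-\lambda_b$, and set $h_j=\lambda_{a_j}-\lambda_{b_j}$. Call $\lambda$ \emph{good} if, for some $\xi\in\m_w$ of degree one, $[\m_w,\xi]$ contains all elements of degree at least two.

\begin{theorem}\label{thm:formula}
Let $w=s_{i_1}\cdots s_{i_\ell}$ be a reduced word and let $z\in S_n$.
\begin{itemize}
\item[(a)] $m_{w_0w,\,w_0z}\leq[C_z]\,(1+s_{i_1})\cdots(1+s_{i_\ell})$.
\item[(b)] If $\lambda$ is a good grading of $w$, then
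\[m_{w_0w,\,w_0z}=[C_z]\,\Big(\frac1{h_1}+s_{i_1}\Big)\cdots\Big(\frac1{h_\ell}+s_{i_\ell}\Big).\]
\end{itemize}
\end{theorem}

Here are two families with good gradings.
\begin{itemize}
\item Suppose $x=w_0w$ avoids $123$, so that $w$ avoids $321$. No value is both the smaller member of one inversion and the larger member of another. Let $\lambda_a=1$ if $a$ is the smaller member of an inversion, and $\lambda_a=0$ otherwise. Then every $h_j$ is $1$, so $\lambda$ is good and (a) is an equality.
\item Suppose $x=w_0w$ is the longest element of $S_{n_1}\times\cdots\times S_{n_p}$. Then $\m_w$ consists of the strictly block lower triangular matrices for the block sizes $n_p,\ldots,n_1$. If these sizes are unimodal, the grading by distance from the block diagonal is good, by A.~Elashvili-V.~Kac \cite{EK}. We use only the sizes $(b,2b,b)$, which we check directly.
\end{itemize}

S.~Billey-G.~Warrington \cite{BW} proved that, for $w$ avoiding $321$, the product in (a) equals $C_w$ exactly when $w$ avoids the \emph{hexagon patterns}
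\[46718235,\quad 46781235,\quad 56718234,\quad 56781234.\]
Hence Theorem~\ref{thm:formula} gives:

\begin{corollary}
Let $x$ avoid $123$. Then $m_{x,y}=0$ for all $y\neq x$ if and only if $w_0x$ avoids the hexagon patterns.
\end{corollary}

We prove Theorem~\ref{thm:formula} in Section~\ref{sec:2} by degenerating one coordinate at a time. A.~Knutson \cite{Knutson} degenerated Schubert varieties in this way, and A.~Knutson-P.~Zinn-Justin \cite{KZJ} studied degenerations of conormal varieties for Grassmannians. The equivariant identity (\ref{eqn:su}) that we obtain is a form of C.~Su's restriction formula \cite{Su}; see also \cite{AMSS}. Part (a) is in the spirit of R.~Hotta's positivity theorem \cite{Hotta}. Products like those in (b) are familiar from the fusion procedure \cite{Molev}. What is new is that these products give individual microlocal multiplicities.

\subsection{Branching}
C.~Monical-B.~Pankow-A.~Yong \cite{MPY} showed that the Edelman-Greene statistic is typically exponentially large. They wrote it as the number of leaves of the transition tree. They then used pattern counts to show that \emph{every} path from the root meets many branch points. No leaf has to be identified.

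We take this method from them. It applies because Theorem~\ref{thm:formula} turns $\sum_y m_{x,y}$ into the number of terms of a positive expansion. There are only $n!$ choices of $y$, so a tree with $2^{cn^2}$ leaves forces one multiplicity to be of that order.

Section~\ref{sec:3} uses two trees. The branch points of the first are hexagon patterns, and this already gives ${\sf M}(n)=2^{\Theta(n^2)}$. The second tree branches at almost every factor of the product, and gives the constants in Theorems~\ref{thm:main} and~\ref{thm:123}. Its nodes are colorings, as in the state sums for webs of M.~Khovanov-G.~Kuperberg \cite{KK}.

\section{A transition recurrence for characteristic cycles}\label{sec:2}

\subsection{Preliminaries}
Let $V$ be a smooth complex variety. The functions $\Eu_Z$, for $Z\subseteq V$ closed and irreducible, are a basis of the constructible functions on $V$. The rule
\[\CC(\Eu_Z)=(-1)^{\dim Z}[T^*_ZV]\]
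defines the characteristic cycle of a constructible function. The characteristic cycle of a perverse sheaf is that of its stalkwise Euler characteristic, and it is effective. Also, $\CC(\alpha\boxtimes\beta)=\CC(\alpha)\times\CC(\beta)$. See \cite{Ginzburg, KaSch}.

Let $A$ be a constructible function on $V\times\C^*$, and put $A_\epsilon=A(\cdot,\epsilon)$. Its \emph{specialization} $\psi A$ is a constructible function on $V$. The value $\psi A(p)$ is the Euler integral of $A_\epsilon$ over a small ball around $p$, where $\epsilon\neq 0$ is much smaller than the radius. We need three standard facts \cite{Ginzburg, Sabbah, Verdier}.
\begin{itemize}
\item[(S1)] Suppose that near $(p,0)$ we have $A(q,\epsilon)=\alpha(\Phi(q,\epsilon))$, where $\alpha$ is constructible, $\Phi$ is holomorphic and $\Phi(q,0)=q$. Then $\psi A(p)=\alpha(p)$.
\item[(S2)] $\psi$ commutes with Euler integration along the fibers of a proper map.
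\item[(S3)] $\CC(\psi A)=\lim_{\epsilon\to0}\CC(A_\epsilon)$, as cycles in $T^*V$.
\end{itemize}

Let $B^-$ be the group of lower triangular matrices, with unipotent radical $U^-$. The \emph{opposite cell} $\Omega^v=B^-vB/B=w_0\Omega_{w_0v}$ has codimension $\ell(v)$. Multiplication gives an isomorphism
\begin{equation}\label{eqn:slice}
(U^-\cap wU^-w^{-1})\times\Omega_w\ \longrightarrow\ wU^-B/B
\end{equation}
onto an open subset of $X$; see \cite[Appendix]{KL:Hecke}. The first factor is identified with $\Omega^w$.

Let $g_i(\zeta)$ be the identity matrix with the block in rows and columns $i,i+1$ replaced by $\left(\begin{smallmatrix}\zeta&1\\1&0\end{smallmatrix}\right)$. For a reduced word $w=s_{i_1}\cdots s_{i_\ell}$, the map
\[(\zeta_1,\ldots,\zeta_\ell)\mapsto g_{i_1}(\zeta_1)\cdots g_{i_\ell}(\zeta_\ell)B\]
identifies $\C^\ell$ with $\Omega_w$, and $0$ with $wB$. The matrix ${\rm diag}(t_1,\ldots,t_n)$ multiplies $\zeta_j$ by $t_{a_j}/t_{b_j}$.

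We regard a function $\gamma:S_n\to\Z$ as the function on $X$ that equals $\gamma(v)$ on $\Omega^v$. We also extend $\gamma$ linearly to the group ring. Define
\[\Lambda_w(\gamma)=(-1)^{\ell(w)}\,\CC(\gamma|_{\Omega_w}),\]
a cycle in $T^*\Omega_w$. Let $m_w(\gamma)$ be the coefficient in $\Lambda_w(\gamma)$ of the cotangent fiber $F_w=T^*_0\Omega_w$. The main example is
\[\gamma_z(v)=(-1)^{\ell(z)}P_{w_0v,w_0z}(1).\]

\begin{lemma}\label{lemma:slice}
$\Lambda_w(\gamma_z)$ is effective, and $m_w(\gamma_z)=m_{w_0w,w_0z}$.
\end{lemma}
\begin{proof}
Let $N=\binom n2$. By \cite{KL:Poincare}, the stalkwise Euler characteristic of $\IC(\overline{\Omega^z})$ is $(-1)^N\gamma_z$. In the chart (\ref{eqn:slice}) this function is constant along the first factor, which has dimension $N-\ell(w)$. So its characteristic cycle there is the product of the zero section of $T^*\Omega^w$ with $\Lambda_w(\gamma_z)$. Now translate by $w_0$.
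\end{proof}

The inversion formula \cite[Theorem~3.1]{KL:Hecke} says that the matrices
\begin{equation}\label{eqn:inversion}
\big(P_{v,z}(1)\big)_{v,z}\quad\text{and}\quad\big((-1)^{\ell(z)+\ell(v)}P_{w_0v,w_0z}(1)\big)_{z,v}
\end{equation}
are inverse to each other. For $Y=\sum_vY(v)\,v$, put $Y^-=\sum_v(-1)^{\ell(v)}Y(v)\,v$. The map $Y\mapsto Y^-$ is a ring automorphism, and (\ref{eqn:inversion}) gives
\begin{equation}\label{eqn:coeff}
[C_z]Y=\gamma_z(Y^-).
\end{equation}

\subsection{Description of the degeneration}
Suppose $w=w's$, where $s=s_i$ and $\ell(w)=\ell(w')+1$. Our coordinates give $\Omega_w=\Omega_{w'}\times\C$. Let $\sigma_\epsilon$ be the automorphism of $T^*\Omega_w$ induced by $(\zeta',\zeta)\mapsto(\zeta',\epsilon\zeta)$. In $T^*\C$, let $O$ be the zero section and $F$ the fiber over $0$. Write $\gamma^s(v)=\gamma(vs)$.

\begin{proposition}\label{prop:transition}
For every $\gamma:S_n\to\Z$,
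\[\lim_{\epsilon\to0}\sigma_\epsilon\Lambda_w(\gamma)=\Lambda_{w'}(\gamma)\times O\ +\ \Lambda_{w'}(\gamma-\gamma^s)\times F.\]
\end{proposition}
\begin{proof}
For $\zeta'\in\Omega_{w'}$, let $g(\zeta')$ be the corresponding product of matrices. Define a function on $(\Omega_{w'}\times{\mathbb P}^1)\times\C^*$ by
\[A(\zeta',\zeta,\epsilon)=\gamma\big(g(\zeta')\,g_i(\zeta/\epsilon)B\big),\]
where $g_i(\infty)B$ means $B$. Over $\zeta\neq\infty$ we have $\CC(A_\epsilon)=\sigma_\epsilon\CC(\gamma|_{\Omega_w})$.

\begin{claim}\label{claim:special}
$\psi A(\zeta',\zeta)$ equals $\gamma(\zeta')$ if $\zeta\neq0$, and equals $\gamma^s(\zeta')$ if $\zeta=0$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:special}:}
First let $\zeta\neq0$, allowing $\zeta=\infty$. Then $g_i(\zeta/\epsilon)B=(1+uE_{i+1,i})B$, where $u=\epsilon/\zeta$. For $u$ small, the chart (\ref{eqn:slice}) for $w'$ shows that
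\[g(\zeta')(1+uE_{i+1,i})B\in U^-g(\phi(\zeta',u))B.\]
Here $\phi$ is locally defined and holomorphic, with $\phi(\zeta',0)=\zeta'$. Since $\gamma$ is $U^-$-invariant, $A(\zeta',\zeta,\epsilon)=\gamma(\phi(\zeta',\epsilon/\zeta))$. The first assertion follows from (S1).

Now suppose $\zeta'\in\Omega^v$. As $\zeta$ ranges over ${\mathbb P}^1$, the flag $g(\zeta')g_i(\zeta/\epsilon)B$ ranges over the line of flags that agree with $\zeta'$ except in dimension $i$. This line meets one of $\Omega^v,\Omega^{vs}$ in a point and the other in the complementary affine line. Therefore
\[\int_{{\mathbb P}^1}A_\epsilon(\zeta',\cdot)\,d\chi=\gamma(\zeta')+\gamma^s(\zeta').\]
This does not depend on $\epsilon$, so by (S2) it is also the integral of $\psi A(\zeta',\cdot)$. By the first assertion, ${\mathbb P}^1\setminus\{0\}$ contributes $\gamma(\zeta')$. Hence $\psi A(\zeta',0)=\gamma^s(\zeta')$.\qed

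\smallskip
By the claim, on $\Omega_{w'}\times\C$ we have
\[\psi A=\gamma\boxtimes{\bf 1}_\C+(\gamma^s-\gamma)\boxtimes{\bf 1}_{\{0\}}.\]
Also $\CC({\bf 1}_\C)=-O$ and $\CC({\bf 1}_{\{0\}})=F$. Apply (S3) and multiply by $(-1)^{\ell(w)}$.
\end{proof}

\begin{example}
Let $w=s_1s_2s_1$ and let $\gamma$ be the indicator function of the identity. On $\Omega_w$, this is the indicator function of the set where $\zeta_2\neq0$ and $\zeta_1\zeta_3+\zeta_2\neq0$. Rescaling turns the second condition into $\zeta_1\zeta_3+\epsilon\zeta_2\neq0$. Near the point $(0,1,0)$ we remove from a ball a Milnor fiber of Euler characteristic $0$. So $\psi A(0,1,0)=1$. This agrees with Claim~\ref{claim:special}, since $(0,1)\in\Omega_{s_1s_2}$ lies in $\Omega^{s_1}$ and $\gamma^{s_1}(s_1)=1$.\qed
\end{example}

\subsection{Proof of Theorem~\ref{thm:formula}}
(a) Suppose $\Lambda_w(\gamma)$ is effective. Then so is its limit. The two terms in Proposition~\ref{prop:transition} have no component in common, so $\Lambda_{w'}(\gamma-\gamma^s)$ is effective. The component $F_w=F_{w'}\times F$ is fixed by $\sigma_\epsilon$, and the other components have effective limits. Hence
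\[m_w(\gamma)\leq m_{w'}(\gamma-\gamma^s).\]
For $w$ the identity, $m_w(\gamma)$ is the value of $\gamma$ at the identity. By induction,
\[m_w(\gamma)\leq\gamma\big((1-s_{i_1})\cdots(1-s_{i_\ell})\big).\]
Take $\gamma=\gamma_z$, and use Lemma~\ref{lemma:slice} and (\ref{eqn:coeff}).

\smallskip
(b) Let $\xi_j$ be the cotangent coordinate dual to $\zeta_j$. Let $t\in\C^*$ act on $T^*\Omega_w$ by
\[(\zeta_j,\xi_j)\mapsto(t^{h_j}\zeta_j,\ t^{1-h_j}\xi_j).\]
This is the action of ${\rm diag}(t^{\lambda_1},\ldots,t^{\lambda_n})$ composed with scaling of the fibers. It therefore preserves every component of $\Lambda_w(\gamma)$.

An invariant cycle of codimension $\ell$ has a class in $H^*_{\C^*}(T^*\Omega_w)=\Z[\tau]$. Write this class as $\deg(\cdot)\,\tau^\ell$. The degree of a coordinate subspace is the product of its normal weights. Thus $\deg F_w=h_1\cdots h_\ell$, and in the last coordinate $\deg O=1-h_\ell$ and $\deg F=h_\ell$.

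The action commutes with $\sigma_\epsilon$, so passing to the limit preserves degrees. By Proposition~\ref{prop:transition},
\begin{align*}
\deg\Lambda_w(\gamma)&=(1-h_\ell)\deg\Lambda_{w'}(\gamma)+h_\ell\deg\Lambda_{w'}(\gamma-\gamma^s)\\
&=\deg\Lambda_{w'}(\gamma-h_\ell\gamma^s).
\end{align*}
This step does not use that $\lambda$ is good. So by induction,
\begin{equation}\label{eqn:su}
\deg\Lambda_w(\gamma)=\gamma\big((1-h_1s_{i_1})\cdots(1-h_\ell s_{i_\ell})\big).
\end{equation}

\begin{claim}\label{claim:zero}
If $\lambda$ is good, every component of $\Lambda_w(\gamma_z)$ other than $F_w$ has degree $0$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:zero}:}
By (\ref{eqn:slice}), $F_w$ is the conormal space to $\Omega^w$ at $wB$. The trace form identifies this space with $\m_w$, and the $\xi_j$-axis with $\C E_{b_ja_j}$. The group $1+\m_w\subseteq B^-$ fixes $wB$ and acts on $\m_w$ by conjugation.

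Call $\xi\in\m_w$ \emph{nondegenerate} if it does not lie in the conormal variety of $\overline{\Omega^v}$ for any $v\neq w$. Each of those varieties meets the conormal bundle of $\Omega^w$ in a proper closed $B^-$-stable subset. Since $B^-$ is transitive on $\Omega^w$, the nondegenerate elements form a dense open subset of $\m_w$. This subset is stable under $1+\m_w$.

Let $\m_w^1$ be the degree one part of $\m_w$. Since $\lambda$ is good, the conjugation map
\[(1+\m_w)\times\m_w^1\to\m_w\]
has surjective differential at some point $(1,\xi)$. It is therefore dominant, and so $\m_w^1$ contains a nondegenerate element $\xi_0$.

The point $(0,\xi_0)\in T^*\Omega_w$ is fixed by $\C^*$, since $\xi_0$ involves only coordinates with $h_j=1$. By (\ref{eqn:slice}) and nondegeneracy, it lies on no component of $\Lambda_w(\gamma_z)$ other than $F_w$. Restriction to a fixed point is an isomorphism on the equivariant cohomology of a vector space. The class of a subvariety that misses this point restricts to zero.\qed

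\smallskip
By Claim~\ref{claim:zero} and Lemma~\ref{lemma:slice}, $\deg\Lambda_w(\gamma_z)=h_1\cdots h_\ell\,m_{w_0w,w_0z}$. Now apply (\ref{eqn:su}) and (\ref{eqn:coeff}).\qed

\begin{example}
Let $w=4231=s_3s_1s_2s_1s_3$ and $\lambda=(1,0,0,-1)$. This grading is good, and $(h_1,\ldots,h_5)=(1,1,2,1,1)$. The product in Theorem~\ref{thm:formula}(b) has coefficient sum $2^4\cdot\frac32=24$. There are $20$ permutations $v\leq w$, and $P_{v,w}(1)=2$ for the four with $v\leq2143$. So $C_w$ also has coefficient sum $24$, and the product equals $C_w$. Hence $m_{1324,y}=0$ for $y\neq1324$, as is known.\qed
\end{example}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:123} and~\ref{thm:typical}}\label{sec:3}

A product of Kazhdan-Lusztig basis elements is a nonnegative integer combination of them \cite{Springer}. It is nonzero, since its coefficients in the basis $S_n$ have positive sum. For such a product $Y$, set
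\[D(Y)=\sum_z[C_z]Y\ \geq1.\]

Since $1+s_i=C_{s_i}$, the right side of Theorem~\ref{thm:formula}(a) is at most the coefficient of the permutation $z$ in the same product. That coefficient is at most $2^{\ell(w)}$. Hence
\begin{equation}\label{eqn:upper}
m_{x,y}\leq2^{\binom n2-\ell(x)}\qquad\text{for all }x,y\in S_n.
\end{equation}
This proves the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:123}.

\subsection{Hexagons as branch points}
Let $\kappa_k=k+1,\ldots,2k,1,\ldots,k\in S_{2k}$, which avoids $321$. Put $k-i+j$ in box $(i,j)$ of a $k\times k$ square. Read the boxes in any order in which each box precedes those to its right and below it. The result is a reduced word for $\kappa_k$.

\begin{proposition}\label{prop:hexagon}
If $x=w_0\kappa_{4b}\in S_{8b}$, then $\sum_y m_{x,y}\geq2^{b^2}$.
\end{proposition}
\begin{proof}
Cut the square into $b^2$ blocks of size $4\times4$, and read it one block at a time. Each block gives a shifted reduced word for the hexagon pattern $\kappa_4=56781234$. By Theorem~\ref{thm:formula}, $\sum_y m_{x,y}=D(Y_1\cdots Y_{b^2})$, where $Y_t$ is the product of the $1+s_i$ over the $t$-th block. By \cite{BW}, each $Y_t$ is a sum of at least two basis elements.

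Form a tree with root $Y_1\cdots Y_{b^2}$. The children of a node at depth $t-1$ are obtained by replacing $Y_t$ with each of its summands, counted with multiplicity. Every path from the root to a leaf meets $b^2$ branch points, so there are at least $2^{b^2}$ leaves. The root is the sum of the leaves. Each leaf is a product of basis elements, and so contributes at least $1$ to $D$.
\end{proof}

In particular, ${\sf M}(n)\geq2^{n^2/64}/n!$ when $8$ divides $n$.

\subsection{The coloring tree}
A \emph{gate} is the sum of all permutations of two or three consecutive positions. Thus a gate is $C_{s_i}$ or $C_{s_is_{i+1}s_i}$, and it has $2$ or $6$ terms.

\begin{proposition}\label{prop:gates}
Let $Y=G_1\cdots G_L\in\Z[S_n]$ be a product of gates, and let $|Y|$ be the product of their numbers of terms. For every integer $r\geq2$,
\[D(Y)\ \geq\ |Y|\cdot6^{-2L/r}\cdot(1+2rn)^{-9rn}.\]
\end{proposition}
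\noindent\emph{Proof of Proposition~\ref{prop:gates}:}
Put $R=2r$. A \emph{coloring} is a word $c\in\{0,\ldots,R-1\}^n$. The group $S_n$ acts on colorings on the right by $c\cdot v=c\circ v$. Write $\langle c\,Y^-,c'\rangle$ for the coefficient of $c'$ in $c\cdot Y^-$.

\begin{claim}\label{claim:leaves}
There are colorings $c,c'$ with $|\langle c\,Y^-,c'\rangle|\geq|Y|\,6^{-2L/r}R^{-n}$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:leaves}:}
Let $c(i)$ be the residue of $i$ modulo $R$. We build a tree ${\mathcal T}$ with root $c$. Consider a node at depth $j-1$, and its letters in the positions of $G_j$. If two of them agree, the node has no children. Otherwise it has one child for each rearrangement of these letters.

The element $G_j^-$ annihilates a coloring with a repeated letter in these positions. It sends any other coloring to the signed sum of its children. The sign of a child is $-1$ raised to the change in the number of inversions of the word. So all paths from $c$ to a given $c'$ carry the same sign. Hence $|\langle c\,Y^-,c'\rangle|$ is the number of nodes at depth $L$ labelled $c'$.

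Choose a residue $o$ modulo $r$, and cut between positions $i$ and $i+1$ whenever $i\equiv o$. This divides the positions into \emph{windows} of length at most $r$. A gate is \emph{cut} if it meets two windows; it cannot meet three. Each gate is cut for at most two values of $o$. We may therefore choose $o$ so that at most $2L/r$ gates are cut.

Consider the paths in ${\mathcal T}$ that leave the word unchanged at each cut gate. Along these paths no letter leaves its window. The letters in two adjacent windows are distinct, since $R=2r$. So these paths never stop early, and every uncut gate is a branch point with all of its $2$ or $6$ children. There are thus at least $|Y|6^{-2L/r}$ nodes at depth $L$. They carry at most $R^n$ labels.\qed

\begin{claim}\label{claim:tnn}
For all colorings $c,c'$, we have $|\langle c\,Y^-,c'\rangle|\leq D(Y)\,(1+Rn)^{4Rn}$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:tnn}:}
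For an $n\times n$ matrix $A$, write $A_u=\prod_iA_{i,u(i)}$. The \emph{Kazhdan-Lusztig immanants} are
\[\Imm_y(A)=\sum_u(-1)^{\ell(u)-\ell(y)}P_{w_0u,w_0y}(1)\,A_u.\]
They are nonnegative when $A$ is totally nonnegative; see B.~Rhoades-M.~Skandera \cite{RS}. By (\ref{eqn:inversion}), $A_y=\sum_uP_{y,u}(1)\Imm_u(A)$. So $0\leq\Imm_y(A)\leq A_y$ for such $A$. Define
\[f(A)=\sum_v(-1)^{\ell(v)}Y(v)\,A_{w_0v}=\sum_z(-1)^{\ell(z)}\big([C_z]Y\big)\,\Imm_{w_0z}(A).\]
It follows that, for totally nonnegative $A$,
\begin{equation}\label{eqn:tnn}
|f(A)|\leq D(Y)\,\big(\max_{i,j}A_{ij}\big)^n.
\end{equation}

Now take $A_{ij}=p_i\cdot q_j$, with $p_i,q_j\in{\mathbb R}^R$. Then $f(A)$ is linear in each of these $2n$ vectors. Let $e_0,\ldots,e_{R-1}$ be the standard basis. For $p_i=e_{c'(i)}$ and $q_j=e_{c(w_0(j))}$, we get $f(A)=\langle c\,Y^-,c'\rangle$.

Let $\nu(t)=(1,t,\ldots,t^{R-1})$ and $T_i=\{(i-1)R+1,\ldots,iR\}$. By Lagrange interpolation, for every $i$ and $k$,
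\[e_k=\sum_{t\in T_i}\Big([\theta^k]\prod_{t'\in T_i\setminus\{t\}}\frac{\theta-t'}{t-t'}\Big)\,\nu(t).\]
The absolute values of these coefficients sum to at most $R(1+Rn)^{R-1}\leq(1+Rn)^R$.

Expand each $p_i$ using $T_i$, and each $q_j$ using $T_j$. This writes $\langle c\,Y^-,c'\rangle$ as a linear combination of values $f(A)$, whose coefficients have absolute values summing to at most $(1+Rn)^{2Rn}$. Each matrix that occurs has the form $A_{ij}=\nu(t_i)\cdot\nu(t'_j)$, with $0<t_1<\cdots<t_n\leq Rn$ and $0<t'_1<\cdots<t'_n\leq Rn$. Vandermonde matrices with increasing positive nodes are totally nonnegative. By the Cauchy-Binet formula, so is $A$. Its entries are at most $(1+Rn)^{2R}$. Now apply (\ref{eqn:tnn}).\qed

\smallskip
The proposition follows from the two claims, since $R^n\leq(1+Rn)^{rn}$.\qed

\subsection{Conclusion of the proofs}
We need a standard restriction property; compare \cite{BB} for Kazhdan-Lusztig polynomials.

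\begin{lemma}\label{lemma:coset}
Partition the positions into intervals. Suppose $x$ and $y$ take the same set of values on each interval, and let $x^{(t)},y^{(t)}$ be their patterns on the $t$-th interval. Then $m_{x,y}=\prod_tm_{x^{(t)},y^{(t)}}$.
\end{lemma}
\begin{proof}
Project $X$ to the corresponding partial flag variety. The image of $X_y$ has an open Schubert cell $\Omega$. The part of $X_y$ over $\Omega$ is open in $X_y$, and is isomorphic to $\Omega\times\prod_tX_{y^{(t)}}$. This isomorphism takes $\Omega_x$ to $\Omega\times\prod_t\Omega_{x^{(t)}}$. Both $\IC$ and $\Eu$ are intrinsic, local, and multiplicative on products. So the lemma follows from (\ref{eqn:index}).
\end{proof}

In particular, ${\sf M}(n)$ is weakly increasing.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:main}:}
By (\ref{eqn:upper}) and monotonicity, it remains to prove the lower bound when $n=4b$. Let
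\[w=3b+1,\ldots,4b,\ \ b+1,\ldots,3b,\ \ 1,\ldots,b.\]
Let $\lambda$ equal $1$, $0$ and $-1$ on the first $b$, middle $2b$ and last $b$ indices respectively. Then $\m_w$ has blocks $(2,1)$ and $(3,2)$ of degree one, and a block $(3,1)$ of degree two.

Take $\xi$ to be an injective $2b\times b$ matrix in block $(2,1)$. For $\eta$ in block $(3,2)$, we have $[\eta,\xi]=\eta\xi$, and this ranges over all of block $(3,1)$. So $\lambda$ is good.

We obtain a reduced word for $w$ from the following lines in the $(t,p)$-plane:
\begin{itemize}
\item the rising lines $p=2j+t$, for $1\leq j\leq b$;
\item the horizontal lines $p=k$, for $2\leq k\leq2b+1$;
\item the falling lines $p=2i-t$, for $1\leq i\leq b$.
\end{itemize}
Number the lines from bottom to top at the far left, and record the crossings from left to right. The three families have $\lambda=1,0,-1$ respectively, and the final order is $w$.

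A rising line and a falling line meet at height $i+j$, which is on a horizontal line. So there are $b^2$ triple points. The remaining $2b^2$ crossings are simple and have $h=1$. Read each triple point as $s_as_{a+1}s_a$, for the appropriate $a$. Its three letters have $h=1,2,1$, and
\[(1+s_a)\Big(\frac12+s_{a+1}\Big)(1+s_a)=C_{s_as_{a+1}s_a}.\]
Hence the product $Y$ in Theorem~\ref{thm:formula}(b) is a product of $L=3b^2$ gates, with
\[|Y|=6^{b^2}2^{2b^2}=24^{n^2/16}.\]
By that theorem, ${\sf M}(n)\geq D(Y)/n!$. Apply Proposition~\ref{prop:gates} with $r=\lceil\sqrt n\,\rceil$.\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:123}:}
The upper bound is (\ref{eqn:upper}). The permutation $w=w_0x$ avoids $321$ and has length $d$. By Theorem~\ref{thm:formula}, $\sum_ym_{x,y}=D(Y)$, where $Y$ is a product of $d$ gates and $|Y|=2^d$. By Proposition~\ref{prop:gates}, for $2\leq r\leq n+2$,
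\[\log_2\max_ym_{x,y}\ \geq\ d-O(d/r+rn\log n).\]
Take $r=2+\lfloor\sqrt{d/(n\log n)}\rfloor$.\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:typical}:}
By Theorem~\ref{thm:main}, we can fix $k$ and $\rho,\pi\in S_k$ with $m_{\rho,\pi}\geq2$. Note that $\rho\neq\pi$. Divide the positions into $\lfloor n/k\rfloor$ intervals of length $k$ and a remainder. The patterns of a random $y$ on these intervals are independent and uniform. Let $Q$ be the number of them equal to $\pi$. Then $Q$ is binomial with mean $\lfloor n/k\rfloor/k!$. By Hoeffding's inequality, there is $c>0$ such that ${\mathbb P}(Q\geq cn)\geq1-e^{-cn}$ for large $n$.

Choose a set $I$ of these $Q$ intervals. Rearrange the values of $y$ on each interval of $I$ into the pattern $\rho$, and call the result $x_I$. The $2^Q$ permutations $x_I$ are distinct. By Lemma~\ref{lemma:coset}, $m_{x_I,y}\geq2^{\#I}$. This gives both assertions.\qed

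\subsection{Remarks}
Theorem~\ref{thm:formula}(b) suggests that the lower constant in Theorem~\ref{thm:main} can be raised. For the block sizes $(b,2b,2b,b)$, so that $n=6b$, the product has coefficient sum
\[\Big(2^8\cdot\big(\tfrac32\big)^4\cdot\tfrac43\Big)^{b^2}=12^{n^2/12}=2^{(0.2987\ldots)n^2}.\]
We do not know how to write this product in terms of gates. Without that, the signs in Claim~\ref{claim:leaves} may cancel, so our argument does not apply.

\begin{problem}
Does $\lim_{n\to\infty}n^{-2}\log_2{\sf M}(n)$ exist? Is it $(\log_212)/12$?
\end{problem}

The proof of Theorem~\ref{thm:typical} uses only patterns of bounded size, and we have no reason to think that its bound is sharp.

\begin{problem}
Is $\max_xm_{x,y}=2^{\Theta(n^2)}$ for almost all $y\in S_n$?
\end{problem}

\end{document}
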